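# Spectral density and L²-torsion are not quasi-isometry invariants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct bi-Lipschitz equivalent groups of type F∞ whose spectral density functions are inequivalent near zero and whose heat traces on 2-chains decay differently. We show that the vanishing and the sign of L²-torsion are not quasi-isometry invariants, which answers a question of Lück. We also disprove both parts of the Lott–Lück conjecture for aspherical spaces: a closed 5-dimensional solvmanifold has a transcendental Novikov–Shubin number, and a finite aspherical complex has a vanishing one.

## 1. Introduction

Let $\mathcal NG$ be the von Neumann algebra of a group $G$. For a matrix $D$ over $\mathcal NG$ put
$$F_D(\lambda)=\operatorname{tr}1_{(0,\lambda^2]}(D^*D).$$
Write $f\preceq g$ if $f(\lambda)\le Cg(C\lambda)$ for some $C$ and all small $\lambda$. Write $f\simeq g$ if also $g\preceq f$.

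Suppose $G$ is of type F∞, that is, it has a classifying space with finite skeleta. Let $\partial_p$ be the cellular boundary maps of the universal cover, and put $F_p^G=F_{\partial_p}$. The $\simeq$-class of this *spectral density function* depends only on $G$ [GS]. Its exponent is the *Novikov–Shubin number*
$$\alpha_p(G)=\liminf_{\lambda\to0}\frac{\log F_p^G(\lambda)}{\log\lambda}.$$

### Previous results

Cipriani, Guido and Isola [CGI] extended these numbers to self-similar complexes. They proved invariance under rough isometries for the Laplacian on functions, assuming heat kernel bounds. Suchla [Su] developed their theory further.

The underlying question is whether the spectrum near zero depends only on large-scale geometry. Gromov suggested that the numbers $\alpha_p$ do [Gro, 8.A₆]. Lück's problem list asks whether the Novikov–Shubin invariants, or the vanishing of L²-torsion, are quasi-isometry invariants [Lü08]. The results I know of are all positive.

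- The decay of the heat kernel on functions is a quasi-isometry invariant of groups (Pittet and Saloff-Coste [PS]).
- All $\alpha_p$ are quasi-isometry invariants of *amenable* groups of type F∞ (Sauer [Sa]).
- Bendikov, Pittet and Sauer [BPS] announced that the whole class of $F_p$ is invariant under uniform measure equivalence. For amenable groups this relation is quasi-isometry.
- Vanishing of L²-torsion is invariant under uniform measure equivalence, assuming a determinant conjecture (Lück, Sauer and Wegner [LSW]).

Lott and Lück [LL] conjectured that Novikov–Shubin numbers of coverings of finite complexes are positive and, when finite, rational. Group ring elements violating this were found by Grabowski [Gr15, Gr16], by Grabowski and Virág, and by Kotowski and Virág [KV]. These do not give aspherical examples, and [Gr16] notes that the conjecture "could still be true in the case of a finite aspherical CW-complex".

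### New results

**Theorem A.** *There are bi-Lipschitz equivalent groups $\mathbf G,\mathbf H$ of type F∞, a constant $c>0$ and a sequence $\lambda_k\to0$ such that*
$$F_3^{\mathbf H}(\lambda_k)\ \ge\ \exp\!\big(c|\log\lambda_k|^{1/4}\big)\;F_3^{\mathbf G}\big(c|\log\lambda_k|^{1/4}\lambda_k\big)\ >\ 0 .$$
*In particular $F_3^{\mathbf H}\not\simeq F_3^{\mathbf G}$. Such pairs exist in every degree $p\ge3$.*

*Moreover, for the Laplacians on 2-chains there is no constant $C$ with $\operatorname{tr}e^{-t\Delta_2^{\mathbf H}}\le C\operatorname{tr}e^{-t\Delta_2^{\mathbf G}/C}$ for all large $t$.*

**Theorem B.** *There are pairwise bi-Lipschitz equivalent groups $\Gamma_{m,n}$, $m,n\ge1$, that are residually finite, L²-acyclic and have finite classifying spaces, and whose L²-torsion is $\rho^{(2)}(\Gamma_{m,n})=(m-n)c$ for a fixed $c>0$.*

**Theorem C.**

(i) *Let $A\in GL_n(\mathbb Z)$ be diagonalizable over $\mathbb C$, with no eigenvalue of modulus one. Let $\chi_1,\dots,\chi_n$ be the logarithms of the moduli of its eigenvalues, and let $h=\sum_{\chi_i>0}\chi_i$ be its entropy. Then*
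$$\alpha_2(\mathbb Z^n\rtimes_A\mathbb Z)=\min_{s\ge0}\Big(\sum_{i=1}^n\max(1,s|\chi_i|)-sh\Big).$$
*For $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)\oplus\left(\begin{smallmatrix}3&1\\2&1\end{smallmatrix}\right)$, the mapping torus is a closed aspherical 5-manifold with the transcendental invariant*
$$\alpha_2=3-\frac{\log\frac{3+\sqrt5}{2}}{\log(2+\sqrt3)} .$$

(ii) *There is a group with a finite classifying space and $\alpha_3=0$.*

For $n=2$, part (i) gives $\alpha_2=1$ for Sol manifolds, where [LL] proved $\alpha_2\ge1$.

Theorem A concerns the full spectral density class. The two groups have the same exponent $\alpha_3$ (Remark 4.2), so **the quasi-isometry invariance of the exponent alone is not settled here.**

**The idea of Theorem A.** In a central extension of a hyperbolic triangle group, a certain spectral projection has trace $p_0+\theta/8\pi$ at the central character $e^{i\theta}$. For $l$ commuting copies, the trace $(p_0+\theta/8\pi)^l$ is much larger than $p_0^l$ once $\theta\gg1/l$. The quadratic form testing all $l$ copies pays only $l\theta^2$ for the twist. We exploit the range $1/l\ll\theta\ll l^{-1/2}$.

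Below, $c$ and $C$ are positive constants that may change from line to line.

## 2. Realizing modules in the homology of groups

We use two standard facts [Fa, Lü97].

- If two matrices over $\mathcal NG$ have isomorphic cokernels, up to finitely generated projective summands, then their spectral density functions are equivalent.
- The ring $\mathcal NG$ is semihereditary. Hence $\operatorname{coker}\partial_p$ and $H_{p-1}(G;\mathcal NG)$ differ by such a summand.

Also, $F_D$ does not change when $G$ is replaced by a larger group.

Let $G$ and its subgroups $S_1,\dots,S_n$ be of type F∞. Let $M$ be the quotient of $\bigoplus_j\mathbb Z[G/S_j]$ by the submodule generated by elements $r_1,\dots,r_m$.

Build a 2-complex $L$ with one vertex $*$ and one oriented loop for each element of $\bigsqcup_jG/S_j$. Choose a nonempty word $w_i$ in the loops representing $r_i$. For each $g\in G$ and each $i$, attach a polygon along $gw_i$. Then $G$ acts cocompactly on $L$, cell stabilizers fix their cells pointwise, and $H_1(L)=M$. After three barycentric subdivisions, $L$ is a flag simplicial complex.

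Let $\mathbb F$ be the free group of rank two and put $K=\mathbb F^3$. The graph product $K_L$ is generated by copies $K_v$ of $K$, one for each vertex $v$ of $L$, with copies at adjacent vertices commuting. Put
$$\mathbf G=K_L\rtimes G .$$
This is a graph-wreath product in the sense of [KM]. The following computation is in the spirit of [DO].

**Proposition 2.1.** *The group $\mathbf G$ is of type F∞. It has a finite classifying space if $G$ and all $S_j$ do. With $\mathcal N=\mathcal N\mathbf G$,*
$$H_0(\mathbf G;\mathcal N)=H_1(\mathbf G;\mathcal N)=0,\qquad H_2(\mathbf G;\mathcal N)\cong\mathcal N\otimes_{\mathbb ZG}M .$$
*Consequently $F_3^{\mathbf G}\simeq F_D$ for every finite presentation matrix $D$ of $M$.*

*Proof.* For a possibly empty simplex $\kappa$ of $L$, put $K_\kappa=\prod_{v\in\kappa}K_v$. Let $Y$ be the order complex of the poset of cosets $wK_\kappa$ in $K_L$. It is contractible: for finite $L$ this is [Da], and in general one takes the union over finite full subcomplexes.

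The group $\mathbf G$ acts cocompactly on $Y$. Every simplex is a translate of a chain $K_{\kappa_0}<\dots<K_{\kappa_r}$, whose stabilizer is $K_{\kappa_0}\times G_{\kappa_r}$. This gives the finiteness statements [Ge, §7.3].

Since $\mathbb F$ is nonamenable, its augmentation ideal contains an element that is invertible in $\mathcal N\mathbb F$, namely the graph Laplacian. So $H_0(\mathbb F;V)=0$ for every $\mathcal N\mathbb F$-module $V$. The homology of a subgroup with coefficients in $\mathcal N$ is a module over the von Neumann algebra of any subgroup commuting with it. Repeated use of the Hochschild–Serre spectral sequence therefore gives
$$H_j(K\times S;\mathcal N)=0\qquad(j\le2)$$
for every subgroup of $\mathbf G$ of the form $K\times S$.

Let $Y_s\subset Y$ be the subcomplex of chains with $\kappa_0\neq\emptyset$. All its cell stabilizers have this form, so its equivariant homology with coefficients in $\mathcal N$ vanishes in degrees at most 2.

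The chain complex of $(Y,Y_s)$ is induced from that of the $G$-pair $(\operatorname{Cone}L,L)$. Hence for $j\le2$,
$$H_j(\mathbf G;\mathcal N)\cong H_j^G(\operatorname{Cone}L,L;\mathcal N)\cong H^G_{j-1}(L,*;\mathcal N).$$
The second isomorphism comes from the triple $(\operatorname{Cone}L,L,*)$. Finally, $H_0(L,*)=0$ and $H_1(L,*)=M$, which gives the result. ∎

**Proposition 2.2.** *Let $G$ and $H$ be central extensions of a group $\Gamma$ of type F∞ by $\langle z\rangle\cong\mathbb Z$, both containing a subgroup $Q$. Let $\beta:H\to G$ be a bi-Lipschitz bijection over $\Gamma$ with $\beta(hq)=\beta(h)q$ for $q\in Q$.*

*Suppose that each $S_j$ is trivial or $\langle z\rangle$. Use the same relations $r_i$ for $G$ and $H$, with $j$-th coordinate in $\mathbb ZQ$ if $S_j=1$ and in $\mathbb Z\Gamma$ if $S_j=\langle z\rangle$. Then, for a common choice of the words $w_i$, the groups $\mathbf G$ and $\mathbf H$ are bi-Lipschitz equivalent.*

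*Proof.* Choose the words $w_i$ so that, when $S_j=1$, they use only loops indexed by $Q$. Map the cells of $L_H$ indexed by $H$ using $\beta$, and the cells indexed by $\Gamma$ using the identity. The hypotheses say that this respects the attaching maps. We get an isomorphism $\varphi:L_H\to L_G$ such that $\varphi(hv)=\beta(h)\varphi(v)$ for all $h\in H$ and all $v$ in a finite set $V_0$ of orbit representatives of vertices.

The group $\mathbf H$ is generated by $H$ and the $K_v$ with $v\in V_0$. Consider the bijection $(w,h)\mapsto(\varphi_*w,\beta(h))$. It intertwines right multiplication by $K_v$ with right multiplication by $K_{\varphi(v)}$, for $v\in V_0$. On each left coset of $H$ it is $\beta$. So it and its inverse are Lipschitz. ∎

## 3. A projection whose trace depends on the central character

Let $\Sigma$ be the hyperbolic $(4,4,4)$ triangle group, with the central extension
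$$\tilde\Sigma=\langle g_1,g_2,z\mid z\text{ central},\ g_1^4=g_2^4=1,\ (g_1g_2)^4=z\rangle .$$

The element $z$ has infinite order. Indeed, the standard lifts of the three rotations to $\widetilde{PSL}_2(\mathbb R)$ satisfy $\gamma_1^4=\gamma_2^4=\gamma_3^4=\gamma_1\gamma_2\gamma_3=z_0$, where $z_0$ generates the centre [Mi]. Adjoin a central fourth root of $z_0$. Then $g_j\mapsto\gamma_jz_0^{-1/4}$, $z\mapsto z_0$ defines a homomorphism.

Central extensions of hyperbolic groups by $\mathbb Z$ are given by bounded cocycles [NR]. So there is a section $s:\Sigma\to\tilde\Sigma$ with $s(1)=1$ and
$$s(g)s(g')=s(gg')z^{\omega(g,g')},\qquad\sup|\omega|<\infty. \tag{3.1}$$

Let $\tau_\theta$ be the positive trace on $\mathbb C\tilde\Sigma$ with $\tau_\theta(z^m)=e^{im\theta}$ and $\tau_\theta(g)=0$ for $g\notin\langle z\rangle$. Thus $\tau_0$ is the canonical trace of $\Sigma$.

That traces of projections can vary with a twist is familiar from the hyperbolic quantum Hall effect [CHMM]. Here is an explicit instance.

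**Lemma 3.1.** *There are $\theta_0>0$, $p_0\in(0,1)$ and a self-adjoint $x\in\mathbb Q(i)\tilde\Sigma$ with the following property. For $|\theta|\le\theta_0$, the element $x$ has a uniformly bounded inverse in the GNS representation of $\tau_\theta$, and*
$$\tau_\theta\big(1_{(-\infty,0)}(x)\big)=p_0+\frac{\theta}{8\pi}.$$

*Proof.* Let $\zeta=(3+4i)/5$, which has modulus one and is not a root of unity. Put $u_j=\zeta g_j$. For $0\le r\le1$ define
$$\Psi(r)=\frac{1+ru_1}{1-ru_1}+\frac{1+ru_2}{1-ru_2}=2(1-ru_1)^{-1}(1-r^2u_1u_2)(1-ru_2)^{-1}.$$
Since $u_j^4=\zeta^4\ne1$, the element $x=i\Psi(1)$ lies in $\mathbb Q(i)\tilde\Sigma$. It is self-adjoint, being a sum of Cayley transforms of unitaries.

In the GNS representation, $(u_1u_2)^4=\zeta^8e^{i\theta}$. So $\Psi(r)$ has a uniformly bounded inverse for small $\theta$. Also $\operatorname{Re}\Psi(r)\ge0$, so the principal logarithm of $\Psi(r)$ is defined. We have
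$$\tau_\theta\log\Psi(r)=\log2+\tau_\theta\log(1-r^2u_1u_2)-\sum_{j=1,2}\tau_\theta\log(1-ru_j),$$
because both sides agree at $r=0$ and have derivative $\tau_\theta(\Psi^{-1}\Psi')$.

The last sum does not depend on $\theta$. Since $g_1g_2$ has order four in $\Sigma$, the power series of the logarithm gives
$$\tau_\theta\log(1-r^2u_1u_2)=\tfrac14\log(1-r^8\zeta^8e^{i\theta}).$$
At $r=1$, the imaginary part of this is a constant plus $\theta/8$. On the other hand $\Psi(1)=-ix$, so
$$\operatorname{Im}\tau_\theta\log\Psi(1)=\pi\big(\tau_\theta(1_{(-\infty,0)}(x))-\tfrac12\big).$$
This proves the formula. Its values lie in $[0,1]$ on both sides of $\theta=0$, so $0<p_0<1$. ∎

Fix an integer $b\ge2$ and put $a=b^4$ and $B=(4a)^a$, with $b$ so large that
$$2^{-a}\le p_0/8. \tag{3.2}$$

Call a real number *small* if its modulus is at most $1/a$, and *large* if it is at least $2$. By polynomial approximation there is a rational polynomial that, for all $|\theta|\le\theta_0$, is small on the negative spectrum of $x$ and large on the positive spectrum. Let $y$ be its value at $x$, and let $\nu_\theta$ be the distribution of $y$ under $\tau_\theta$.

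For $|\theta|\le\theta_0$, a sample from $\nu_\theta$ is small with probability $p_0+\theta/8\pi$, and is large otherwise.

## 4. Proof of Theorem A

### 4.1. The base groups

Let $\mathrm{Th}$ be Thompson's group $F$, acting on the set $X$ of dyadic rationals in $(0,1)$. Fix $x_0\in X$ and an element $t\in\mathrm{Th}$ that moves it. The points $t^jx_0$ are then distinct. Put
$$W=(\mathbb Z/2)\wr_X\mathrm{Th},\qquad Q=\mathrm{Th}\times W\times W,\qquad\Gamma=\Big(\bigoplus_X\Sigma\Big)\rtimes Q,$$
where $Q$ acts through its first factor.

The group $\mathrm{Th}$ has finitely many orbits on each $X^m$, with stabilizers of type F∞. So $\Gamma$ is of type F∞ by [KM, Theorem A].

Let $\tilde E$ be the quotient of $\bigoplus_X\tilde\Sigma$ that identifies all copies of $z$. Put
$$H=\tilde E\rtimes Q,\qquad G=\Gamma\times\langle z\rangle .$$
Apply the section $s$ in each coordinate and define $\beta:H\to G$ by
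$$\beta\big(s(n)z^mq\big)=nz^mq,\qquad n\in\textstyle\bigoplus_X\Sigma,\quad q\in Q .$$

This bijection commutes with right multiplication by $Q$ and by $z$. Right multiplication by a generator of the copy of $\tilde\Sigma$ at $x_0$ changes only one coordinate. By (3.1), $\beta$ respects it up to a bounded power of $z$. Hence $\beta$ satisfies the hypotheses of Proposition 2.2. Quasi-isometrically trivial extensions assembled from infinitely many bounded classes also appear in [FS].

We place $y$ in the coordinate $x_0$. For $G$ we use its image in $\mathbb Q(i)\Sigma$. The elements $z$ and $y_j=t^{-j}yt^j$ commute. Their mixed moments show that they have the following joint law.

> We have $z=e^{i\theta}$ with $\theta$ uniform in $(-\pi,\pi]$. Given $\theta$, the $y_j$ are independent. Their law is $\nu_\theta$ in the case of $H$, and $\nu_0$ in the case of $G$.

### 4.2. The matrix

We use the block decomposition of lamplighter operators, as in [DS, Gr16]. In $\mathbb QW$, let $e$ be the averaging projection of the lamp at $x_0$, and put $N=te$. The projections $t^jet^{-j}$ are independent and have trace $1/2$.

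Decomposing according to runs of these projections identifies $N$ with a direct sum of nilpotent shifts $\mathbf e_j\mapsto\mathbf e_{j+1}$ on $\mathbb C^k$, $k\ge1$. The trace becomes $\sum_k2^{-k-1}\operatorname{Tr}_k$. The projections onto the first and last basis vectors are $E=1-NN^*$ and $E'=1-N^*N$.

Let $N_1,E_1$ and $N_2,E_2$ be these elements in the two copies of $W$. We get blocks $\mathbb C^k\otimes\mathbb C^l$ of weight $2^{-k-l-2}$. On such a block define the numbers
$$\rho=a^{-k},\qquad\sigma=B^{-l},\qquad\mu=b^{-k}\rho\sigma,\qquad\delta=(l-a^k)(2a)^{-k-l}.$$
Let $\hat\rho$ be the operator equal to $\rho E_1$ on each block. Similarly let $\hat\sigma,\hat\mu,\hat\delta$ be $\sigma E_1E_2$, $\mu E_1E_2$, $\delta E_1E_2$.

Let $D_0$ be the operator matrix sending $(u,v,f)$ to
$$\begin{gathered}(z-1)f,\qquad(y-N_1^*)f,\qquad E_1f-\hat\rho v,\qquad(1-tN_2)E_1v-\hat\sigma u,\\ \hat\mu u,\qquad\hat\delta u,\qquad(1-E_1)v,\qquad(1-E_1E_2)u.\end{gathered}\tag{4.1}$$
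Here $t$ lies in the first factor of $Q$. This defines a matrix for each of $G$ and $H$. Call their spectral density functions $F^G$ and $F^H$.

We now replace $D_0$ by an integer matrix. For rational $r,r'\in(0,1)$ and $m=1,2$, on a block of size $k$,
$$E(1-rN^*)^{-1}E'(1-r'N)^{-m}E=k^{m-1}(rr')^{k-1}E .$$
So the four hatted operators lie in the ring generated by $\mathbb QQ$ and by bounded inverses of elements of $\mathbb QQ$.

Every element of this ring has the form $UA^{-1}V$. Here $U$, $A$, $V$ are a row, a square matrix and a column over $\mathbb QQ$, and $A$ is invertible over $\mathcal NQ$. To see this, use block diagonal matrices for sums and block triangular matrices for products.

Replace each term $UA^{-1}V\xi$ in (4.1), where $\xi$ is $u$ or $v$, by $Uw$. Here $w$ is a new vector of variables, and we add the rows $Aw-V\xi$. The new matrix comes from the direct sum of the old one and $A$ by invertible row and column operations. So its cokernel over the von Neumann algebra is unchanged.

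Next replace $i$ by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, which doubles the spectral density function. Finally clear denominators row by row.

The result presents a module over $\mathbb ZG$, respectively $\mathbb ZH$. Because of the rows $(z-1)f$, the generators belonging to $f$ are fixed by $z$. Their coefficients have the same images in $\mathbb Z\Gamma$ in the two cases. All other coefficients are identical and lie in $\mathbb ZQ$.

Propositions 2.1 and 2.2 therefore give bi-Lipschitz equivalent groups $\mathbf G,\mathbf H$ of type F∞ with
$$F_3^{\mathbf G}\simeq F^G,\qquad F_3^{\mathbf H}\simeq F^H. \tag{4.2}$$

### 4.3. Estimates on one block

Conjugation by $\operatorname{diag}(t,t^2,\dots,t^l)$ turns $tN_2$ into $N_2$, and turns $y$ into $\operatorname{diag}(y_1,\dots,y_l)$. The last two rows of (4.1) contribute only the eigenvalue 1.

What remains is a random quadratic form in $u\in\mathbb C$, $v\in\mathbb C^l$ and $f\in\mathbb C^{k\times l}$:
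$$\begin{aligned}q={}&|e^{i\theta}-1|^2\|f\|^2+\sum_{j=1}^l\sum_{m=1}^k|y_jf_{m,j}-f_{m+1,j}|^2+\sum_{j=1}^l|f_{1,j}-\rho v_j|^2\\&+\sum_{j=1}^l|v_j-v_{j-1}|^2+(\mu^2+\delta^2)|u|^2 .\end{aligned}$$
Here $v_0:=\sigma u$ and $f_{k+1,j}:=0$.

The form is positive definite, so $D_0$ is injective. For $\lambda<1$ and either group,
$$F(\lambda)=\sum_{k,l\ge1}2^{-k-l-2}\;\mathbb E\,\#\{\text{eigenvalues of }q\text{ at most }\lambda^2\}. \tag{4.3}$$

Call a block *good* if $l=a^k$. On a good block,
$$\delta=0,\qquad\rho=1/l,\qquad\rho\sigma=l^{1/4}\mu .$$

**Lemma 4.1.** *Let $e_1\le e_2$ be the two lowest eigenvalues of $q$. Almost surely the following hold, with $c$ independent of all parameters.*

1. *$e_2\ge cl^{-2}$ and $e_1\ge cl^{-2}(\mu^2+\delta^2)$.*
2. *If the block is good and $J$ of the $y_j$ are large, then $e_1\ge cJl^{1/2}\mu^2$.*
3. *If the block is good, all $y_j$ are small, and $|\theta|\le l^{-3/4}$, then $e_1\le4\mu^2$.*

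*Proof.* We first show that
$$\|v\|^2+\|f\|^2\le Cl^2\big(q+\sigma^2|u|^2\big). \tag{4.4}$$
Cauchy–Schwarz gives $|v_j-\sigma u|^2\le lq$. This bounds $\|v\|^2$, and then $\sum_j|f_{1,j}|^2$, as required.

If $|\theta|>\theta_0$, then $\|f\|^2\le Cq$. Otherwise each $y_j$ is small or large. Let $f_j\in\mathbb C^k$ be the $j$-th column of $f$, and put $g_j=(y_j-N^*)f_j$.

- If $y_j$ is large, then $\|f_j\|\le\|g_j\|$.
- If $y_j$ is small, forward recursion gives $\|f_j\|\le2(|f_{1,j}|+\|g_j\|)$.

Since $\sum_j\|g_j\|^2\le q$, this proves (4.4).

Taking $u=0$ in (4.4) bounds $e_2$. Combining (4.4) with $q\ge(\mu^2+\delta^2)|u|^2$ bounds $e_1$, since $\sigma,\mu,|\delta|\le1$. This proves (1).

For (2) we may assume $J\ge1$. If $y_j$ is large, write
$$\rho\sigma u=\rho(\sigma u-v_j)+(\rho v_j-f_{1,j})+f_{1,j}.$$
This gives
$$\rho^2\sigma^2|u|^2\le3\big(\rho^2lq+|f_{1,j}-\rho v_j|^2+\|g_j\|^2\big).$$
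Summing over these $j$ and using $\rho l=1$ yields $J\rho^2\sigma^2|u|^2\le6q$. Since $l\sigma\le1$, inequality (4.4) now gives
$$|u|^2+\|v\|^2+\|f\|^2\le Cl^2q+C|u|^2\le\frac{Cq}{J\rho^2\sigma^2}.$$
This is (2).

For (3), take $u=1$, $v_j=\sigma$ and $f_{m,j}=\rho\sigma y_j^{m-1}$. Then
$$q\le\rho^2\sigma^2(2l\theta^2+la^{-2k})+\mu^2\le4\mu^2 .\qquad∎$$

### 4.4. Comparing the two groups

Fix a good block $(k,l)$ with $k$ large. Let $w=2^{-k-l-2}$ be its weight, and let $\mu=l^{-5/4}B^{-l}$ be its parameter.

**Lower bound for $H$.** By (4.3) and Lemma 4.1(3),
$$F^H(2\mu)\ \ge\ w\int_{l^{-3/4}/2}^{l^{-3/4}}\Big(p_0+\frac\theta{8\pi}\Big)^l\frac{d\theta}{2\pi}\ \ge\ wp_0^l\exp(cl^{1/4}). \tag{4.5}$$

**Upper bound for $G$.** We sort the blocks $(k',l')$ into four classes.

- *Blocks with $k'+l'\ge al$.* Each has at most $3k'l'$ eigenvalues. By (3.2), their total contribution is at most $Cl^32^{-al}\le wp_0^l$.
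- *Blocks with $k'+l'<al$ that are not good.* Here $|\delta|\ge(2a)^{-al}=2^{al}B^{-l}$. By Lemma 4.1(1), all their eigenvalues exceed $l^2\mu^2$.
- *Good blocks with $k'<k$.* Here $l'\le l/a$, so Lemma 4.1(1) gives $e_1\ge cl^{-9/2}B^{-2l/a}>l^2\mu^2$.
- *The block $(k,l)$.* Here $e_2>l^2\mu^2$ and $e_1\ge cJl^{1/2}\mu^2$. The variable $J$ is binomial with parameters $l$ and $1-p_0$.

Since $J=0$ has probability $p_0^l$, for a small constant $c$ we get
$$F^G(cl^{1/4}\mu)\le2wp_0^l. \tag{4.6}$$

Lemma 4.1(3) also shows that $F^G(\lambda)>0$ for all $\lambda>0$. As $|\log\mu|$ is comparable to $l$, statements (4.2), (4.5) and (4.6) prove the inequality in Theorem A.

**Heat traces.** Put $\Theta(T)=\int e^{-T\lambda^2}dF(\lambda)$. By (4.5),
$$\Theta^H(\mu^{-2})\ge e^{-4}wp_0^l\exp(cl^{1/4}).$$
For any fixed $C_1$ and large $k$, the four classes above give
$$\Theta^G(\mu^{-2}/C_1)\le wp_0^l+3e^{-l^2/C_1}+w\big(p_0+e^{-c\sqrt l/C_1}\big)^l\le3wp_0^l .$$

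For both $\mathbf G$ and $\mathbf H$, the second L²-Betti number is zero, because $D_0$ is injective. Also $F_2$ vanishes near zero, because $H_1=0$ in Proposition 2.1. So $\operatorname{tr}e^{-T\Delta_2}$ equals $\int e^{-T\lambda^2}dF_3$ up to $O(e^{-cT})$.

By (4.2), this integral is comparable to $\Theta$ up to constant factors, rescaling of time, and an error $O(e^{-cT})$. At times comparable to $\mu^{-2}$, these errors are negligible compared with $wp_0^l$. This proves the statement on heat traces.

**Higher degrees.** Over $\mathcal N\mathbb F$, the chain complex of $\mathbb F$ is homotopy equivalent to a free module of rank one in degree 1. Hence $F_{p+1}^{\mathbf G\times\mathbb F}\simeq F_p^{\mathbf G}$. Multiplying both groups by $\mathbb F^{p-3}$ gives examples in degree $p$. ∎

**Remark 4.2.** Both groups have $\alpha_3=\log2/\log B$. By Lemma 4.1(1), a block with $k+l=n$ has $\sqrt{e_1}\ge cn^{-9/4}B^{-n}$, which gives the lower bound. Testing $u=1$, $v=f=0$ on good blocks gives $\sqrt{e_1}\le2B^{-l}$, and hence the upper bound.

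## 5. Proof of Theorem B

We adapt Whyte's argument [Wh] that the sign of the Euler characteristic is not a quasi-isometry invariant.

Let $\Lambda$ be the fundamental group of a closed oriented hyperbolic 3-manifold of volume $V$ with positive first Betti number. Choose a subgroup $\Lambda_m$ of each index $m$. These groups are L²-acyclic and of determinant class, and $\rho^{(2)}(\Lambda_m)=-mV/6\pi$ [Lü02, Chapters 3–4].

Put $P=\Lambda_m$ and $P'=\Lambda_n\times\mathbb F$, and define
$$\Gamma_{m,n}=(\mathbb Z\times P)*_P(P\times P')*_{P'}(P'\times\mathbb Z).$$
This is the graph product of $\mathbb Z,P,P',\mathbb Z$ along a path. It has a finite classifying space and is residually finite [Gre]. Residual finiteness ensures that its L²-torsion does not depend on the choice of that space [Lü02, Chapter 13].

We apply the product and sum formulas [Lü02, Theorem 3.93]. The product formula says that $\rho^{(2)}(U\times U')=\chi(U')\rho^{(2)}(U)$ when $U$ is L²-acyclic and of determinant class. So $\rho^{(2)}(P')=nV/6\pi$, and the three vertex groups of the amalgam are L²-acyclic with torsion zero. By the sum formula, $\Gamma_{m,n}$ is L²-acyclic and
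$$\rho^{(2)}(\Gamma_{m,n})=-\rho^{(2)}(P)-\rho^{(2)}(P')=(m-n)\frac V{6\pi}.$$

Quasi-isometric nonamenable groups are bi-Lipschitz equivalent [Wh]. So there are bi-Lipschitz bijections $\Lambda_m\to\Lambda$ fixing the identity. Following [JŚ], apply the resulting bijections of the four factors to each syllable of a reduced word. By the normal form theorem for graph products [Gre], this defines a bijection $\Gamma_{m,n}\to\Gamma_{1,1}$.

Right multiplication by a generator changes, creates or deletes a single syllable that can be shuffled to the end of the word. So the bijection and its inverse are Lipschitz. ∎

## 6. Proof of Theorem C

### 6.1. Torus bundles

The group $\mathbb Z^n\rtimes_A\mathbb Z$ acts freely, properly, cocompactly and isometrically on $\mathbb R^n\times\mathbb R$ with the metric $dt^2+\sum e^{-2\chi_it}dx_i^2$. The class of $F_2$ can be computed from the exterior derivative on 1-forms [Lü02, §2.4].

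Take the Fourier transform in $x$. At frequency $\xi$, put $\eta=i\sum\xi_jdx_j$. The differential becomes $\eta\wedge{}+dt\wedge\partial_t$, and covectors have norm $|\xi|_t^2=\sum e^{2\chi_it}|\xi_i|^2$.

Let $N_\xi(\lambda)$ be the rank of the spectral projection of $d^*d$ for $[0,\lambda^2]$, on the 1-forms orthogonal to exact forms. Translating $t$ by one acts on frequencies by the volume-preserving map $\xi\mapsto(e^{\chi_i}\xi_i)$. Let $\Omega$ be a fundamental domain for this map. Lemma 6.1 below shows that the kernel is zero for almost every $\xi$. Unfolding the Plancherel formula therefore gives
$$F_2(\lambda)\simeq\int_\Omega N_\xi(\lambda)\,d\xi. \tag{6.1}$$

Split $\xi=\xi_++\xi_-$ according to the sign of $\chi_i$. We may assume that both parts are nonzero. Then $|\xi_+|_t$ increases and $|\xi_-|_t$ decreases in $t$. Define $t_\pm$ by $|\xi_\pm|_{t_\pm}=1$, and put
$$\ell=t_+-t_-,\qquad\varepsilon=\max\big(|\xi_+|_{t_-},\,|\xi_-|_{t_+}\big).$$

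**Lemma 6.1.** *There is $c>0$ such that for $\lambda<c$:*

1. *$N_\xi(\lambda)\le1$.*
2. *$N_\xi(\lambda)=0$ unless $\ell>0$ and $c\varepsilon\le\lambda$.*
3. *$N_\xi(\lambda)=1$ if $\ell\ge1$ and $\varepsilon\ell\le c\lambda$.*

*Proof.* Compactly supported smooth forms $\omega=f+g\,dt$ form a core. Let $\|[\omega]\|$ be the norm modulo exact forms. We have
$$d\omega=dt\wedge(f'-g\eta)+\eta\wedge f .$$
Put $\gamma(t)=\int_{-\infty}^tg$ and $m=\gamma(\infty)$, and let $r=f-\gamma\eta+m\eta_+$.

Then $r'=f'-g\eta$. The part $r_+$ vanishes near $+\infty$, and $r_-$ vanishes near $-\infty$. Hardy's inequality with exponential weights gives $\|r\|\le C\|d\omega\|$.

Let $\psi$ rise smoothly from 0 to 1 on $[t_0,t_0+1]$, and put $\omega_0=\psi\eta-\eta_++\psi'dt$. Then $\|\omega_0\|\le C(1+|\xi|_{t_0})$, and
$$\omega-d(\gamma-m\psi)=r+m\omega_0,\qquad m\,\eta_-\wedge\eta_+=\eta\wedge r-\eta\wedge f .$$
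By the first identity, $\|[\omega]\|\le C\|d\omega\|$ on the hyperplane $m=0$. This proves (1).

Integrating the second identity over $[t_0,t_0+1]$ bounds $|m|$. Together with the first identity this gives, for every $t_0$,
$$\|[\omega]\|\le C\Big(1+\frac{(1+|\xi|_{t_0})^2}{|\xi_-|_{t_0}|\xi_+|_{t_0}}\Big)\|d\omega\| .$$
If $\ell\le0$, choose $t_0$ with $|\xi_-|_{t_0}=|\xi_+|_{t_0}\ge1$. The factor is then bounded. If $\ell>0$, one of the choices $t_0=t_\pm$ makes it at most $C/\varepsilon$. This proves (2).

For (3), translate so that $t_-=t_0=0$. Let $\omega=\vartheta\omega_0$, where $\vartheta$ is a cutoff equal to 1 on $[0,\ell]$ and supported in $[-1,\ell+1]$. Then
$$d\omega=\vartheta'dt\wedge(\psi\eta-\eta_+)-\vartheta\,\eta_-\wedge\eta_+ .$$
The function $|\xi_-|_t|\xi_+|_t$ is log-convex, so it is at most $\varepsilon$ on $[0,\ell]$. Hence $\|d\omega\|\le C\varepsilon\sqrt\ell$.

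For a test function $\phi$ and points $s\in[-2,-1]$, $s'\in[\ell+1,\ell+2]$, we have
$$1=\int_s^{s'}(\psi'-\phi')+\phi(s')-\phi(s).$$
On both intervals $\omega=0$ and $|\xi|_t\ge1$. Averaging over $s$ and $s'$ gives $1\le C\sqrt\ell\,\|\omega-d\phi\|$. So $\|d\omega\|\le C\varepsilon\ell\,\|[\omega]\|$, which proves (3). ∎

The function minimized in Theorem C can be written as
$$\Phi(s)=\sum_{\chi_i>0}\max(1,s\chi_i)+\sum_{\chi_i<0}(1-s|\chi_i|)_+ .$$
Let $\alpha=\min\Phi$. For large $T$ define
$$R_i(s)=\begin{cases}e^{-T\max(1,s\chi_i)}&\chi_i>0,\\ e^{-T(1-s|\chi_i|)_+}&\chi_i<0,\end{cases}$$
so that $\prod_iR_i(s)=e^{-T\Phi(s)}$.

**Upper bound.** Take $\Omega=\{0\le t_-<1\}$. If $\xi\in\Omega$ has $\ell>0$, $\varepsilon\le e^{-T}$ and $j\le t_+<j+1$, then $|\xi_i|\le CR_i(j/T)$ for all $i$. Since $\Phi(s)\ge sh$, Lemma 6.1 and (6.1) give
$$F_2(ce^{-T})\le C\sum_{j\ge0}e^{-T\Phi(j/T)}\le CTe^{-\alpha T}.$$

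**Lower bound.** Let $s$ minimize $\Phi$. It is positive, since $\Phi$ decreases near 0. Let $U$ be the set of $\xi$ with $R_i(s)/2n\le|\xi_i|\le R_i(s)/n$ for all $i$. On $U$,
$$-CT\le t_-\le0,\qquad sT\le t_+\le CT,\qquad\varepsilon\le e^{-T}.$$
Each orbit meets $U$ at most $CT$ times, because one step shifts $t_-$ by one. Lemma 6.1(3) and (6.1) give
$$F_2(CTe^{-T})\ge cT^{-1}e^{-\alpha T}.$$

The two bounds show that $\log F_2(\lambda)/\log\lambda\to\alpha$.

In the stated example, the $\chi_i$ are $\pm\log(2+\sqrt3)$ and $\pm\log\frac{3+\sqrt5}2$. The minimum is at $s=1/\log(2+\sqrt3)$, which gives the stated value. The two numbers are units of infinite order in different real quadratic fields, so they are multiplicatively independent. The ratio of their logarithms is transcendental by the Gelfond–Schneider theorem. This proves (i).

### 6.2. A vanishing Novikov–Shubin number

Let $G=\mathbb Z^2\rtimes_A\langle t\rangle$ with $A$ hyperbolic. By Proposition 2.1 it suffices to find $D\in\mathbb ZG$ whose spectral density function has exponent zero. This phenomenon is due to Kotowski and Virág [KV]. We include a short argument with integer coefficients.

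Let $x$ be a nontrivial element of $\mathbb Z^2$, and put
$$w_\pm=3\pm(x+x^{-1}),\qquad D=w_+-w_-t .$$
After Fourier transform, $D$ is the family of operators on $\ell^2(\mathbb Z)$ given by
$$(D_\xi f)(j)=w_+(\hat A^j\xi)f(j)-w_-(\hat A^j\xi)f(j+1).$$
Here $\xi\in\mathbb T^2$, and $\hat A$ is a hyperbolic toral automorphism. The operator $D$ is injective, because $G$ is torsion-free and elementary amenable [Li].

The smooth function $\phi=\log(w_+/w_-)$ has mean zero, and it equals $\log5$ at the fixed point $0$. By Livšic's theorem it is not a coboundary. So its Birkhoff sums $S_j$ satisfy the functional central limit theorem with positive variance [DP]. Hence, for large $n$, the event
$$S_n\ge\sqrt n,\qquad S_{2n}\le0$$
has probability at least $c$.

On this event put $f(j)=e^{S_j}$ for $0\le j\le2n$, and $f(j)=0$ elsewhere. Then $D_\xi f$ is supported on $\{-1,2n\}$, and $\|D_\xi f\|\le Ce^{-\sqrt n}\|f\|$.

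Repeat this construction on consecutive intervals of length $2n+2$. The resulting vectors are orthogonal and have orthogonal images, so
$$F_D(Ce^{-\sqrt n})\ge\frac c{2n+2}.$$
The exponent of $F_D$ is therefore zero. Proposition 2.1, applied to $M=\mathbb ZG/\mathbb ZG\,D$, proves (ii). ∎
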